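# Von Neumann line bundles and the asymptotic cohomology of transcendental classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every real $(1,1)$-class on a projective manifold is the first Chern class of a holomorphic line bundle, provided the transition functions may take values in a finite von Neumann algebra. The cohomology of the tensor powers of such a bundle obeys the holomorphic Morse inequalities, and its growth depends only on the class. This extends Küronya's asymptotic cohomology functions to all of $H^{1,1}(X,\mathbb R)$, and solves a problem of Demailly for projective manifolds. In degree $0$ one recovers Boucksom's volume, and the higher degrees detect the Kähler cone.

**Résumé.** Nous montrons que toute classe réelle de type $(1,1)$ sur une variété projective lisse est la première classe de Chern d'un fibré holomorphe de rang un sur une algèbre de von Neumann finie. La croissance de la cohomologie de ses puissances ne dépend que de cette classe. Les fonctions de Küronya s'étendent ainsi à tout $H^{1,1}(X,\mathbb R)$.

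**Mathematics Subject Classification 2020.** 32J25, 32L10, 14C30, 46L10

**Key words.** Asymptotic cohomology, Lefschetz theorem on $(1,1)$-classes, holomorphic Morse inequalities, von Neumann dimension, volume, Kähler cone.

## 1. Main results

Let $X$ be a connected compact complex $n$-fold and $L$ a holomorphic line bundle on $X$. The Riemann–Roch formula computes the alternating sum of the numbers $h^q(X,L^k)$. Their individual growth is measured by
$$\widehat h^q(X,L)=\limsup_{k\to+\infty}\frac{n!}{k^n}h^q(X,L^k).\tag{1.1}$$
For $X$ projective, Küronya [Kur06] showed that (1.1) defines a continuous homogeneous function on the Néron–Severi space $\mathrm{NS}_{\mathbb R}(X)$. Given a smooth closed real $(1,1)$-form $u$, let $X(u,q)$ be the set where $u$ has signature $(n-q,q)$, and put
$$m_q(u)=\int_{X(u,q)}(-1)^qu^n.\tag{1.2}$$
The holomorphic Morse inequalities [Dem85] give $\widehat h^q(X,L)\le m_q(u)$ for all $u\in c_1(L)$.

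The integrals (1.2) make sense for every class in $H^{1,1}(X,\mathbb R)$, a space which is often much larger than $\mathrm{NS}_{\mathbb R}(X)$. In [Dem10], Demailly set the goal of extending $\widehat h^q$ naturally to this space, and stressed that the difficulty already occurs for projective $X$. His candidate counts small eigenvalues for approximately holomorphic line bundles and equals $\inf_{u\in\alpha}m_q(u)$. Whether it agrees with (1.1) is his Question 1.13. He confirmed this on projective manifolds when $q=0$ or $n=2$ [Dem11a].

Later work on transcendental classes has centred on the volume $\mathrm{Vol}(\alpha)$ of Boucksom [Bou02], which is defined by positive currents rather than by sections. The Morse inequality for a difference of nef classes was proved by Witt Nyström [WN19] on projective manifolds and by Tosatti [Tos26] on Kähler manifolds. Liu, Ma, Marinescu and Qin [LMMQ26] obtained $\mathrm{Vol}(\alpha)\ge m_0(u)-m_1(u)$ on projective manifolds, and on Kähler manifolds under a nonvanishing hypothesis. These works do not attach cohomology groups to $\alpha$. We do so by enlarging the notion of line bundle.

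**(1.3) Definition.** *Let $M$ be a von Neumann algebra with a faithful normal tracial state $\tau$. A von Neumann line bundle over $M$ is a holomorphic bundle $E\to X$ with fibre $L^2(M)$, whose transition functions are norm-holomorphic maps to the invertible elements of $M$, acting on the left. The cohomology groups of its sheaf of holomorphic sections are right $M$-modules, and we set*
$$h^q(X,E)=\dim_MH^q(X,E).$$

A hermitian metric on $E$ is locally a smooth function $h$ with positive invertible values in $M$. The trace of its Chern curvature is the closed real form
$$\tau(\Theta_{E,h})=-\frac i{2\pi}\partial\overline\partial\,\tau(\log h).$$
Its Bott–Chern class does not depend on $h$, and we denote it by $c_1(E)$. The dual $E^*$ is a von Neumann line bundle over $M^{\rm op}$. The tensor product of bundles over $M$ and $M'$ is one over $M\overline\otimes M'$, and $c_1$ is additive. In particular $E^k$ is defined over $M^{\overline\otimes k}$. For $M=\mathbb C$ these are the usual notions.

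Our first result is a Lefschetz theorem with no integrality condition.

**(1.4) Theorem.** *On a projective manifold $X$, every class in $H^{1,1}(X,\mathbb R)$ is the first Chern class of a von Neumann line bundle.*

The bundle lives on $X$ itself, which may be simply connected. Although its curvature is operator valued, only the trace matters asymptotically.

**(1.5) Theorem.** *Let $E$ be a von Neumann line bundle on a compact complex manifold $X$, and let $u\in c_1(E)$ be smooth. The numbers $h^j(X,E^k)$ are finite, and*
$$\sum_{j\le q}(-1)^{q-j}h^j(X,E^k)\le\frac{k^n}{n!}\sum_{j\le q}(-1)^{q-j}m_j(u)+o(k^n),$$
*with equality for $q=n$.*

The bundle in Theorem 1.4 is far from unique, but the growth of its cohomology is canonical.

**(1.6) Theorem.** *Let $X$ be projective and fix a norm on $H^{1,1}(X,\mathbb R)$. There is a constant $C$ such that any two von Neumann line bundles $E,E'$, over arbitrary algebras and with classes $\alpha,\alpha'$, satisfy*
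$$\limsup_{k\to+\infty}\frac{n!}{k^n}\big|h^q(X,E^k)-h^q(X,E'^k)\big|\le C(\|\alpha\|+\|\alpha'\|)^{n-1}\|\alpha-\alpha'\|.$$

We may therefore define, for every $\alpha\in H^{1,1}(X,\mathbb R)$,
$$\widehat h^q(X,\alpha)=\limsup_{k\to+\infty}\frac{n!}{k^n}h^q(X,E^k),\qquad c_1(E)=\alpha.\tag{1.7}$$

**(1.8) Theorem.** *Let $X$ be a projective manifold.*

(a) *The function $\widehat h^q$ is locally Lipschitz and positively homogeneous of degree $n$ on $H^{1,1}(X,\mathbb R)$. On $\mathrm{NS}_{\mathbb R}(X)$ it coincides with Küronya's function.*

(b) *For every smooth $u\in\alpha$,*
$$m_q(u)-m_{q-1}(u)-m_{q+1}(u)\le\widehat h^q(X,\alpha)\le m_q(u).$$

(c) *One has $\widehat h^q(X,\alpha)=\widehat h^{n-q}(X,-\alpha)$. If $\mu:Y\to X$ is a generically finite surjective morphism of projective manifolds, of degree $d$, then $\widehat h^q(Y,\mu^*\alpha)=d\,\widehat h^q(X,\alpha)$.*

(d) *For $q=0$ the upper limit in (1.7) is a limit, equal to $\mathrm{Vol}(\alpha)$.*

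(e) *A class $\alpha$ is Kähler if and only if all $\widehat h^q$ with $q>0$ vanish on a neighbourhood of $\alpha$.*

By (c), the functions are also defined on Moishezon manifolds, through any projective modification. Part (d) interprets the volume of a transcendental class as the growth of a space of holomorphic sections. Part (e) is the transcendental form of the ampleness criterion of de Fernex, Küronya and Lazarsfeld [FKL07].

Several ingredients have a long history. Von Neumann dimensions entered index theory with Atiyah [Ati76], and bundles over operator algebras with Miščenko and Fomenko [MF79]. Coherent $L^2$-cohomology is developed in [Eys00, CD01], and Morse inequalities on coverings in [TCM01]. Realizing a real class by a line bundle on a universal cover is Gromov's device [Gro91]. We apply it on an Artin neighbourhood, and cross the boundary by Deligne's method [Del70]. The probabilistic replacement of a curvature tensor by its trace has a precedent in [Dem11b].

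We do not treat arbitrary compact complex manifolds, as [Dem10] would wish, and we do not address Question 1.13 there. Nor do we prove that (1.7) is a limit for $0<q<n$; see [Li26] for this problem in the case of ordinary line bundles.

**(1.9) Question.** *Does Theorem 1.4 hold on every compact Kähler manifold?*

Step (3.1) below gives a positive answer for complex tori.

## 2. Morse inequalities for von Neumann line bundles

**(2.1) Dimensions and Hodge theory.** We use Lück's dimension function [Lüc02, Theorem 6.7]. It is defined on all $M$-modules, is additive in short exact sequences, and takes the value $\tau(p)$ on $pM$ for a projection $p$. The dimension of a module is the supremum of the dimensions of its finitely generated submodules.

On a Hilbert module $H=\widehat\bigoplus\,p_iL^2(M)$ with $\sum\tau(p_i)<\infty$, it gives the usual value $\sum\tau(p_i)$. Indeed, for $\xi\in H$ there are projections $p$ of trace arbitrarily close to $1$ such that $\xi p$ lies in the algebraic sum $\bigoplus p_iM$. The quotient of $H$ by this sum therefore has dimension $0$. By additivity and polar decomposition, the image of a bounded morphism between such modules has the same dimension as its closure.

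Fix a hermitian metric on $X$. Let $E$ be a hermitian von Neumann line bundle, possibly tensored with an ordinary vector bundle. Its Dolbeault Laplacian $\square$ has scalar principal symbol, so elliptic regularity holds as in finite rank. So does the Dolbeault lemma.

For $\lambda>0$, the spectral subspaces $\mathcal H^q_\lambda$ of $\square$ associated with $[0,\lambda]$ consist of smooth forms. They form a subcomplex of the Dolbeault complex, whose orthogonal complement is contracted by $\overline\partial{}^*\square^{-1}$. They have finite dimension: locally $\overline\partial$ is a bounded perturbation of the operator of a trivial bundle, and the localization argument of (2.7) below applies. Consequently
$$h^q(X,E)=\dim_M\ker\square^q,\qquad\sum_{j\le q}(-1)^{q-j}h^j(X,E)\le\sum_{j\le q}(-1)^{q-j}\dim_M\mathcal H^j_\lambda,\tag{2.2}$$
with equality for $q=n$.

The first formula shows that $h^q$ is unchanged when $E$ is tensored with the trivial bundle over another algebra. Through the Hodge star operator it also gives $h^q(X,E)=h^{n-q}(X,K_X\otimes E^*)$.

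We shall need sequences slightly more general than $(E^k)$.

**(2.3) Definition.** *A sequence $(E_k)$ is admissible of class $\alpha$ if*
$$E_k=F_1^{k_1}\otimes\cdots\otimes F_p^{k_p},\qquad k_j=t_jk+O(1),\qquad\alpha=\sum t_jc_1(F_j),$$
*where the $F_j$ are fixed von Neumann line bundles, $k_j\in\mathbb N$ and $t_j\ge0$. We write $M_k$ for the algebra of $E_k$.*

Admissibility is preserved by tensor products, duals and pull-backs.

**(2.4) The scalar estimates.** Let $L$ be an ordinary hermitian holomorphic line bundle of curvature $u$, defined near the closure of a smoothly bounded open set $\Omega\subset X$. Let $N_{\Omega,k}(\lambda)$ be the number of Dirichlet eigenvalues $\le\lambda$ of $\frac1k\square$ on $L^k$-valued $(0,q)$-forms. Demailly's spectral theorem ([Dem85, Theorems 2.16 and 3.14]; see also [MM07, §3.2]) states that
$$\lim_{k\to+\infty}k^{-n}N_{\Omega,k}(\lambda)=\int_\Omega\nu_q(x,\lambda)\,dV$$
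for $\lambda>0$ outside a countable set. The density $\nu_q$ depends only on $\lambda$ and the eigenvalues of $u(x)$. It is locally bounded and nondecreasing in $\lambda$, and $\int_X\nu_q(x,\lambda)\,dV\to m_q(u)/n!$ as $\lambda\to0^+$.

There is also a uniform bound
$$N_{\Omega,k}(\lambda)\le Ck^n(1+\lambda)^n\,\mathrm{vol}(\Omega).\tag{2.5}$$
Indeed, the Weitzenböck formula bounds $N_{\Omega,k}(\lambda)$ by the number of eigenvalues of $\nabla^*\nabla$ below $\Lambda=Ck(1+\lambda)$. By Kato's inequality for heat kernels, this number is at most $e\,\mathrm{Tr}\,e^{-\nabla^*\nabla/\Lambda}\le C\Lambda^n\mathrm{vol}(\Omega)$.

The next lemma is a law of large numbers. For $E_k$-valued forms, put
$$Q_k(\sigma)=\frac1k\big(\|\overline\partial\sigma\|^2+\|\overline\partial{}^*\sigma\|^2\big).$$

**(2.6) Lemma.** *Let $(E_k)$ be admissible of class $\alpha$ and let $u\in\alpha$. There are metrics on the $E_k$ and constants $r_0,C>0$ such that, on the coordinate ball $B(x_0,r_0)$ around any point $x_0$, one can find:*

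- *an ordinary hermitian holomorphic line bundle $L$ of curvature $u$;*
- *smooth unitary $M_k$-linear identifications $E_k\simeq L^k\otimes L^2(M_k)$;*
- *constant elements $S_k\ge1$ of $M_k$ with $\tau(S_k^{n+1})\le C$,*

*with the following property. If $Q_k'$ is the quadratic form of $L^k\otimes L^2(M_k)$, and $\sigma$ is supported in $B(x_0,r)$ with $k^{-1/2}\le r\le r_0$, then*
$$Q_k(\sigma)\le2Q_k'(\sigma)+Cr^2\langle S_k\sigma,\sigma\rangle,\qquad Q_k'(\sigma)\le2Q_k(\sigma)+Cr^2\langle S_k\sigma,\sigma\rangle.$$

*Proof.* Choose metrics on the $F_j$ and write $u=\sum t_j\tau(\Theta_{F_j})+\frac i{2\pi}\partial\overline\partial f$. We give $E_k$ the product metric multiplied by $e^{-kf}$.

On the ball, choose unitary frames of the $F_j$ whose connection forms $\theta_j$ vanish at $x_0$. This can be done with $C^\infty$ bounds independent of $x_0$. Split $\theta_j$ into its trace and its traceless part. Since $\tau(\theta_j\wedge\theta_j)=0$, the connection of $E_k$ takes the form
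$$d+k\theta+B_k+O(1).$$
Here $\theta$ is a scalar imaginary $1$-form with $\frac i{2\pi}d\theta=u$, and $B_k$ is a sum of $O(k)$ traceless terms acting on different tensor factors. The connection $d+\theta$ defines $L$.

Let $B_{k,a}$ be the coefficients of $B_k$ in real coordinates, and put
$$S_k=1+\frac1k\sum_a\sum_{|I|\le n+2}\int_{B(x_0,r_0)}(\partial^IB_{k,a})^*(\partial^IB_{k,a})\,dx.$$
Each $\partial^IB_{k,a}(x)$ is $i$ times a sum of $O(k)$ commuting self-adjoint elements. With respect to $\tau$, these are independent, centred and uniformly bounded random variables. The $L^{2n+2}(\tau)$ norm of their sum is therefore $O(\sqrt k)$. Minkowski's inequality in $L^{n+1}(\tau)$ gives $\tau(S_k^{n+1})\le C$.

For $\xi\in L^2(M_k)$, apply the Sobolev embedding $H^{n+2}\subset C^1$ to the function $B_k(x)\xi$, which vanishes at $x_0$. We get
$$|B_k(x)\xi|^2\le Ck|x-x_0|^2\langle S_k\xi,\xi\rangle.$$
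Hence $|Q_k(\sigma)^{1/2}-Q'_k(\sigma)^{1/2}|\le Cr\langle S_k\sigma,\sigma\rangle^{1/2}$, and the lemma follows. ∎

**(2.7) Proof of Theorem 1.5, for every admissible sequence.** Fix $q$ and $0<\varepsilon<1$. Let $N_k(\varepsilon)$ be the dimension of the space $\mathcal H^q_{k\varepsilon}$ of $E_k$.

For small $r$, a fine triangulation gives a finite open cover $(\Omega_a)$ and disjoint open sets $\Omega_a'\subset\Omega_a$, all smoothly bounded, with
$$\Omega_a\subset B(x_a,r),\qquad\sum\mathrm{vol}(\Omega_a\setminus\Omega_a')\le r.$$
Let $S_{k,a}$ be the element given by Lemma 2.6 at $x_a$.

For the lower bound, take on each $\Omega'_a$ the scalar Dirichlet eigenforms with eigenvalue $\le\varepsilon/4$. Tensor them with the range of the spectral projection $\mathbf 1_{\{S_{k,a}\le1/r\}}$, whose trace is at least $1-Cr$. On the direct sum of these modules, $Q_k(\sigma)\le(\varepsilon/2+Cr)\|\sigma\|^2$. For $r$ small and $k$ large, the sum therefore projects injectively into $\mathcal H^q_{k\varepsilon}$, and
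$$N_k(\varepsilon)\ge(1-Cr)\sum_aN_{\Omega'_a,k}(\varepsilon/4).$$

For the upper bound, choose smooth functions $\chi_a$ supported in $\Omega_a$ with $\sum\chi_a^2=1$. If $\sigma\in\mathcal H^q_{k\varepsilon}$, then $\sum Q_k(\chi_a\sigma)\le(2\varepsilon+C_r/k)\|\sigma\|^2$. Thus, for large $k$,
$$\sum_a\Big(Q'_k(\chi_a\sigma)-Cr^2\langle S_{k,a}\chi_a\sigma,\chi_a\sigma\rangle\Big)\le5\varepsilon\sum_a\|\chi_a\sigma\|^2.$$
The left side is the quadratic form of $\bigoplus_a(\frac1k\square_{\Omega_a}\otimes1-1\otimes Cr^2S_{k,a})$. The map $\sigma\mapsto(\chi_a\sigma)$, followed by the spectral projection of this operator on $(-\infty,5\varepsilon]$, is therefore injective. It follows that
$$N_k(\varepsilon)\le\sum_a\tau\big(N_{\Omega_a,k}(5\varepsilon+Cr^2S_{k,a})\big)\le\sum_aN_{\Omega_a,k}(5\varepsilon+Cr)+Crk^n.$$
The last step uses (2.5) and the inequality $\tau(S^n\mathbf 1_{\{S>1/r\}})\le r\,\tau(S^{n+1})$.

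Let $k\to+\infty$, then $r\to0$. All limit points of $k^{-n}N_k(\varepsilon)$ lie between $\int_X\nu_q(x,\varepsilon/5)\,dV$ and $\int_X\nu_q(x,6\varepsilon)\,dV$. Both bounds tend to $m_q(u)/n!$ as $\varepsilon\to0$, and (2.2) concludes the proof. ∎

Adding the inequalities of degrees $q$ and $q-1$, and then those of degrees $q+1$ and $q-2$, we obtain
$$m_q(u)-m_{q-1}(u)-m_{q+1}(u)-o(1)\le\frac{n!}{k^n}h^q(X,E_k)\le m_q(u)+o(1).\tag{2.8}$$

**(2.9) Corollary.** *If the class $\alpha$ of an admissible sequence contains a semipositive form, then $h^0(X,E_k)=\frac{k^n}{n!}\alpha^n+o(k^n)$, and $h^q(X,E_k)=o(k^n)$ for $q>0$.*

## 3. Realization of real (1,1)-classes

We now prove Theorem 1.4. Let $\mathcal V\subset H^{1,1}(X,\mathbb R)$ be the set of Chern classes of von Neumann line bundles. It is a group, by tensor products and duals.

If $E$ has cocycle $(g_{ij})$ over $(M,\tau)$ and $0<t<1$, consider the cocycle $(g_{ij},1)$ over $M\oplus\mathbb C$, with trace $(x,z)\mapsto t\tau(x)+(1-t)z$. Its class is $t\,c_1(E)$. Hence $\mathcal V$ is a real vector space containing $\mathrm{NS}_{\mathbb R}(X)$.

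As in ordinary Chern–Weil theory, the de Rham class of the trace of the curvature can be computed with any $M$-linear connection. Fix a class $\alpha$ and a smooth form $u\in\alpha$.

**(3.1) Construction on a Zariski open set.** By a theorem of Artin [Art73], every smooth complex algebraic variety has a nonempty Zariski open subset $U$ with contractible universal cover. Choose such a $U\subset X$, with universal cover $\widetilde U$ and group $\Gamma$.

On $\widetilde U$, write $u=d\eta$ with $\eta$ real. For $\gamma\in\Gamma$, write $\gamma^*\eta-\eta=d\psi_\gamma$ with $\psi_\gamma$ real and $\psi_1=0$. The functions
$$c(\gamma,\gamma')=\exp2\pi i\big(\psi_{\gamma\gamma'}-\psi_\gamma\circ\gamma'-\psi_{\gamma'}\big)$$
are constant and form a $2$-cocycle of $\Gamma$.

Let $M$ be the associated twisted group von Neumann algebra. It is generated on $\ell^2(\Gamma)$ by the unitaries $v_\gamma:\delta_{\gamma'}\mapsto c(\gamma,\gamma')\delta_{\gamma\gamma'}$, and has the faithful normal trace $\tau(x)=\langle x\delta_1,\delta_1\rangle$. Since $v_\gamma v_{\gamma'}=c(\gamma,\gamma')v_{\gamma\gamma'}$, the formula
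$$\gamma\cdot(x,\xi)=\big(\gamma x,\ e^{2\pi i\psi_\gamma(x)}v_\gamma\xi\big)$$
defines an action of $\Gamma$ on $\widetilde U\times L^2(M)$. This action preserves the unitary connection $\nabla=d-2\pi i\eta$. The quotient is a hermitian bundle on $U$ with
$$\frac i{2\pi}\nabla^2=u\cdot\mathrm{Id}.$$

**(3.2) Extension across the boundary.** By Hironaka's theorem there is a projective modification $\mu:X'\to X$, isomorphic over $U$, such that $X'$ is smooth and $D=X'\setminus U$ is a simple normal crossing divisor. Cover $X'$ by polydiscs $P$ on which $D=\{z_1\cdots z_\ell=0\}$ and $\mu^*u=\frac i{2\pi}\partial\overline\partial\varphi$.

On $P\setminus D$ the connection $\nabla+\partial\varphi$ is flat. Choose a multivalued horizontal frame $f$, normalized by $f^*f=e^{-\varphi}$. Around $z_a=0$ it changes into $fT_a$, where the $T_a$ are commuting unitaries of $M$. By Borel functional calculus, write $T_a=e^{-2\pi iR_a}$, using the determination with values in $[0,1)$. The $R_a$ commute, and
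$$e=f\,z_1^{R_1}\cdots z_\ell^{R_\ell}$$
is a single-valued frame on $P\setminus D$ with $\nabla^{0,1}e=0$.

The transition function between two such frames $e,e'$ is holomorphic off $D$. Let us examine it near a smooth point of $D$, lying on the branch $\{z_1=0\}=\{z_1'=0\}$.

There we have $\varphi-\varphi'=2\,\mathrm{Re}\,\psi$ with $\psi$ holomorphic, and $f'=fe^\psi w$ for a constant unitary $w\in M$. Hence $T_1'=w^{-1}T_1w$ and $R_1'=w^{-1}R_1w$. Up to factors that are holomorphic and invertible at the point, the transition function is
$$z_1^{-R_1}\,w\,(z_1')^{R_1'}=(z_1'/z_1)^{R_1}w.$$
This extends holomorphically and invertibly, because $z_1'/z_1$ is a unit.

By Hartogs' theorem, the transition function and its inverse extend across the singular locus of $D$ as well. We obtain a von Neumann line bundle $E'$ on $X'$. The class $c_1(E')-\mu^*\alpha$ vanishes in $H^2(U,\mathbb R)$, so it is a real combination of the components of $D$.

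**(3.3) Descent to $X$.** Let $X^\circ\subset X$ be the largest open set over which $\mu$ is an isomorphism. Its complement has codimension at least $2$. By Serre's theorem on global generation and the syzygy theorem, the graph of $\mu$ has a resolution on $X'\times X$ of the form
$$0\to\mathcal K\to V'_p\boxtimes V_p\to\cdots\to V'_0\boxtimes V_0\to\mathcal O_{\mathrm{graph}}\to0,\tag{3.4}$$
where $\mathcal K$, $V_i'$ and $V_i$ are ordinary vector bundles.

Replace $E'$ by its tensor product with a sufficiently ample line bundle. The class $c_1(E')-\mu^*\alpha$ remains a real combination of divisors. By the Bochner–Kodaira–Nakano inequality, we may now assume that $\square\ge1$ in positive degrees for all the bundles $E'\otimes V_i'$ and $E'\otimes\mathcal K_x$, $x\in X$. Their higher cohomology then vanishes. Put
$$H_i=H^0(X',E'\otimes V_i'),\qquad F_x=H^0(X',E'\otimes\mathcal K_x).$$
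These are Hilbert $M$-modules of finite dimension.

Kuranishi's usual argument shows that the $F_x$ form a holomorphic bundle. For $x$ near $x_0$, a partition of unity on $X'$ identifies $\mathcal K_x$ with $\mathcal K_{x_0}$, smoothly on $X'$ and holomorphically in $x$. Then $\overline\partial_x=\overline\partial+a(x)$, with $a$ holomorphic in $x$ and $a(x_0)=0$. Let $G=\overline\partial{}^*\square^{-1}$. The operator $1+Ga(x)$ is invertible on $L^2$ sections for $x$ near $x_0$, and we claim that it maps $F_x$ onto $F_{x_0}$.

- If $\overline\partial\sigma=-a\sigma$, then $\overline\partial Ga\sigma=a\sigma$, so $\sigma+Ga\sigma$ is holomorphic.
- If $\sigma+Ga\sigma$ is holomorphic, then $w=\overline\partial_x\sigma=a\sigma-\overline\partial Ga\sigma$ satisfies $\overline\partial{}^*w=0$ and $\overline\partial w=-a\wedge w$. Since $\square\ge1$ and $a$ is small, $w=0$.

The transition functions of $F$ are thus norm-holomorphic with values in $\mathrm{End}_M(F_{x_0})$. This von Neumann algebra has a faithful normal trace $\mathrm{Tr}$ with $\mathrm{Tr}(1)=\dim_MF_{x_0}<\infty$. If $F\ne0$, the same cocycle, with the trace normalized, defines a von Neumann line bundle. In all cases the class $\{\mathrm{Tr}\,\Theta_F\}$ belongs to $\mathcal V$.

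For $x\in X^\circ$, the restriction of (3.4) to $X'\times\{x\}$ resolves the point $\mu^{-1}(x)$. Locally, such a resolution is the direct sum of a Koszul complex of coordinates and a split exact complex. It therefore stays exact when tensored with $E'$. Taking sections, we get a fibrewise exact sequence of bundles on $X^\circ$:
$$0\to F\to H_p\otimes V_p\to\cdots\to H_0\otimes V_0\to E'\to0.$$
The differential plus its adjoint is a smooth $M$-linear isomorphism between the even and odd parts. Hence, in $H^2(X^\circ,\mathbb R)$,
$$c_1(E')=\sum_i(-1)^i(\dim_MH_i)\,c_1(V_i)+(-1)^{p+1}\{\mathrm{Tr}\,\Theta_F\}.$$
On $X^\circ$, the left side differs from $\alpha$ by a real combination of divisors of $X$. As $H^2(X,\mathbb R)\to H^2(X^\circ,\mathbb R)$ is injective, we conclude that $\alpha\in\mathcal V$. Theorem 1.4 is proved. ∎

## 4. Dependence on the Chern class

Küronya compares two line bundles by means of the divisor of a section. A section of a von Neumann line bundle may fail to be invertible on an open set, so we compare along a fat finite subscheme instead.

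Let $A$ be a very ample line bundle on $X$ and $\omega=c_1(A)$. We use the norm
$$\|\alpha\|=\inf\{t>0\ ;\ t\omega\pm\alpha\text{ are Kähler}\}.$$
Choose $g_1,\dots,g_n\in H^0(X,A)$ meeting transversally in a finite set $\Sigma$. After trivializing $A$ near $\Sigma$, they give coordinates $z$ at each point of $\Sigma$.

Let $Z_m$ be the subscheme $\{g_1^m=\dots=g_n^m=0\}$. For a finite direct sum $F$ of von Neumann line bundles over one algebra, the Koszul complex
$$0\to F\to(F\otimes A^m)^{\oplus\binom n1}\to\cdots\to F\otimes A^{nm}\to(F\otimes A^{nm})_{|Z_m}\to0\tag{4.1}$$
is exact. Near $\Sigma$ this is the usual computation with power series, and elsewhere one of the $g_i$ is invertible.

**(4.2) Lemma.** *The map sending a section of $F$ to its Taylor coefficients of degree $<m$ at the points of $\Sigma$ has a cokernel of dimension at most*
$$\sum_{q=1}^n\binom nq\,h^q(X,F\otimes A^{-qm}).$$

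*Proof.* Tensor (4.1) with $A^{-nm}$ and split it into short exact sequences. This gives the stated bound for the cokernel of $H^0(X,F)\to H^0(Z_m,F)$. The module of Taylor coefficients of degree $<m$ is a quotient of $H^0(Z_m,F)$. ∎

Next, let $\mu:Y\to X$ be a generically finite surjective morphism of projective manifolds, étale over a neighbourhood of $\Sigma$. Let $F'$ be a von Neumann line bundle on $Y$ over the same algebra as $F$, and let $\mu^*F\to F'$ be a holomorphic morphism of bundles of modules. Denote by $e(j)$ the sum, over all $q$, of the dimensions of the kernel and cokernel of
$$H^q(X,F\otimes A^j)\to H^q(Y,F'\otimes\mu^*A^j).$$
Define $e(Z_m)$ in the same way for $H^0(Z_m,F)\to H^0(\mu^{-1}Z_m,F')$.

**(4.3) Lemma.** *For every $q$,*
$$|h^q(Y,F')-h^q(X,F)|\le e(0)\le e(Z_m)+\sum_{i=1}^n\binom ni\,e(im).$$

*Proof.* Each number $e$ is the total dimension of the cohomology of a mapping cone. The sequence (4.1) maps to the analogous exact sequence on $Y$. Split both into short exact sequences. The corresponding cones fit into long exact cohomology sequences, so in each triple one value of $e$ is at most the sum of the other two. Adding these inequalities proves the lemma. ∎

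We order multi-indices by degree, then lexicographically. The *leading term* of a power series is its first nonzero term.

**(4.4) Lemma.** *Let $(G_k)$ be an admissible sequence with Kähler class $\beta$ and algebras $M'_k$, and let $\varepsilon>0$ be small. There are holomorphic $M_k'$-linear morphisms*
$$s_k:X\times L^2(M'_k)\to G_k,$$
*multi-indices $I_k$ with $|I_k|\le\varepsilon k$, and elements $b_k\in M_k'$ with $\dim\ker b_k\to0$, such that, in given local frames,*
$$s_k=b_kz^{I_k}+\text{later terms}$$
*at every point of $\Sigma$.*

*Proof.* Let $W=H^0(X,G_k)$ and $V=L^2(M_k')^\Sigma$. Let $t_I:W\to V$ be the bounded morphism giving the coefficients of $z^I$, and put $W_I=\bigcap_{J<I}\ker t_J$.

For small $\varepsilon$, the classes $\beta-q\varepsilon\omega$ with $q\le n$ are Kähler. Lemma 4.2 with $m=\lceil\varepsilon k\rceil$ and Corollary 2.9 give
$$\sum_{|I|<m}\dim\big(V/t_I(W_I)\big)=o(k^n).$$
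The sum has at least $(\varepsilon k)^n/n!$ terms. We can therefore choose $I=I_k$ so that $t_I(W_I)$ has codimension $o(1)$.

Let $\Delta\simeq L^2(M_k')$ be the diagonal of $V$. The restriction $t:W_I\cap t_I^{-1}(\Delta)\to\Delta$ of $t_I$ also has image of codimension $o(1)$. Define $s_k(x)\xi=(t^*\xi)(x)$. By the Cauchy estimates, this is locally a norm-holomorphic function with values in $M'_k$.

At each point of $\Sigma$, its coefficients before $z^I$ vanish, and that of $z^I$ is $b_k=tt^*$. The kernel of $b_k$ is the orthogonal complement of the image of $t$. ∎

**(4.5) Proposition.** *Let $(E_k)$ and $(G_k)$ be admissible of classes $\alpha$ and $\beta$, with $\beta$ Kähler. Then*
$$\limsup_{k\to+\infty}\frac{n!}{k^n}\big|h^q(X,E_k\otimes G_k)-h^q(X,E_k)\big|\le C(\|\alpha\|+\|\beta\|)^{n-1}\|\beta\|,$$
*where $C$ depends only on $(X,A)$.*

*Proof.* Fix $t>\|\alpha\|$ and let $m=\lceil tk\rceil$. We apply Lemma 4.3, with $\mu=\mathrm{id}$, to
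$$1\otimes s_k:\ F=E_k\otimes L^2(M_k')\longrightarrow F'=E_k\otimes G_k.$$
By (2.1), $h^q(X,F)=h^q(X,E_k)$. The kernel of $1\otimes b_k$ has dimension $o(1)$.

We first estimate $e(Z_m)$. At a point of $\Sigma$, a section over $Z_m$ is a polynomial with exponents in the box $[0,m)^n$. Suppose it is killed by $1\otimes s_k$ and has leading term $\xi z^J$. Then either $(1\otimes b_k)\xi=0$, or $J+I_k$ leaves the box. The second case occurs for at most $\varepsilon km^{n-1}$ indices $J$.

Filtering by leading exponents therefore bounds the kernel. The cokernel has the same dimension, because the source and target do. Thus
$$e(Z_m)\le2\,|\Sigma|\,\varepsilon km^{n-1}+o(k^n).$$

We now estimate $e(im)$ for $1\le i\le n$. The curvature of $F\otimes A^{im}$ has operator norm $O(k)$. For a nonzero holomorphic section $\sigma$, it follows that $i\partial\overline\partial\log|\sigma|^2$ is bounded below by $-O(k)$ times a fixed Kähler form. The standard bound on Lelong numbers shows that $\sigma$ vanishes to order $O(k)$ at a given point of $\Sigma$, uniformly in $\sigma$.

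Only $O(k^n)$ leading exponents can therefore occur. If $(1\otimes s_k)\sigma=0$, the leading coefficient of $\sigma$ lies in $\ker(1\otimes b_k)$. Hence the kernel on $H^0$ has dimension $o(k^n)$.

The classes $\alpha+it\omega$ and $\alpha+\beta+it\omega$ are Kähler, so Corollary 2.9 yields
$$e(im)=\frac{k^n}{n!}\big((\alpha+\beta+it\omega)^n-(\alpha+it\omega)^n\big)+o(k^n).$$
Insert both estimates in Lemma 4.3. Then let $k\to+\infty$, $\varepsilon\to0$ and $t\to\|\alpha\|$, in this order. ∎

**(4.6) Proof of Theorem 1.6, for all admissible sequences.** Let $(E_k)$ and $(E_k')$ have classes $\alpha$ and $\alpha'$. Take $t>\|\alpha-\alpha'\|$ and put
$$G_k=E_k'\otimes E_k^*\otimes A^{\lceil tk\rceil},\qquad G_k'=E_k\otimes E_k^*\otimes A^{\lceil tk\rceil}.$$
These sequences are admissible, with Kähler classes of norm at most $2t$. The bundles $E_k\otimes G_k$ and $E_k'\otimes G_k'$ differ only by a permutation of factors, so they have the same $h^q$. Apply Proposition 4.5 to both pairs and let $t\to\|\alpha-\alpha'\|$. ∎

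In particular, two admissible sequences of the same class have the same $h^q$ up to $o(k^n)$. Any of them can be used in (1.7).

## 5. The volume and the Kähler cone

It remains to prove Theorem 1.8. Let $E$ be a von Neumann line bundle with $c_1(E)=\alpha$.

**(5.1) Proof of (a), (b) and (c).** The Lipschitz estimate is Theorem 1.6. For $0<\lambda\le1$, the sequence $E^{\lfloor\lambda k\rfloor}$ is admissible of class $\lambda\alpha$, and its exponents run through all positive integers. This gives homogeneity for such $\lambda$, hence for all $\lambda>0$.

Taking $M=\mathbb C$ shows that (1.7) agrees with (1.1) on classes of line bundles. Homogeneity and continuity extend the agreement to $\mathrm{NS}_{\mathbb R}(X)$. This proves (a), and (b) follows from (2.8).

The duality in (c) follows from (2.1), since $K_X\otimes(E^*)^k$ is admissible of class $-\alpha$.

Now let $\mu:Y\to X$ have degree $d$, and choose $\Sigma$ in the locus over which $\mu$ is étale. Take an ample line bundle $B$ on $Y$ with $d$ sections whose values form a basis of $\bigoplus_{y\in\mu^{-1}(x)}B_y$ for every $x\in\Sigma$. They define a morphism
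$$\mu^*(E^k)^{\oplus d}\to\mu^*E^k\otimes B.$$
The induced map $(E^k)^{\oplus d}\to\mu_*(\mu^*E^k\otimes B)$ is an isomorphism near $\Sigma$. Thus $e(Z_m)=0$, and the maps on $H^0$ are injective by the identity theorem.

Take $m=\lceil tk\rceil$ with $t>\|\alpha\|$. Corollary 2.9, applied on $X$ and on $Y$, gives $e(im)=o(k^n)$ for $i\ge1$. By Lemma 4.3 and (4.6),
$$h^q(Y,\mu^*E^k)=d\,h^q(X,E^k)+o(k^n).\tag{5.2}$$
This proves (c). ∎

**(5.3) Proof of (d).** Recall that $\mathrm{Vol}(\alpha)$ is the supremum of $\int_XT_{\rm ac}^n$ over the closed positive currents $T\in\alpha$, and is $0$ if there are none. On a projective manifold one has
$$\mathrm{Vol}(\alpha)=\inf_{u\in\alpha}m_0(u).$$
This follows from the orthogonality theorem of [WN19], as explained in [KT21]; see also [LMMQ26, Corollary 0.5]. Hence $\widehat h^0(X,\alpha)\le\mathrm{Vol}(\alpha)$ by (b).

Suppose that $\mathrm{Vol}(\alpha)>0$, and let $\varepsilon>0$. The Fujita approximation theorem of [Bou02] gives a projective modification $\mu:Y\to X$ and a decomposition
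$$\mu^*\alpha=\beta+\sum t_j\{D_j\},$$
where the $D_j$ are prime divisors, $t_j\ge0$, and $\beta$ is Kähler with $\beta^n\ge\mathrm{Vol}(\alpha)-\varepsilon$.

By Theorem 1.4, $\beta=c_1(G)$ for a von Neumann line bundle $G$ on $Y$. The sequence $G^k\otimes\mathcal O(\sum\lfloor t_jk\rfloor D_j)$ is admissible of class $\mu^*\alpha$, and its module of sections contains $H^0(Y,G^k)$. By (5.2), (4.6) and Corollary 2.9,
$$\liminf_{k\to+\infty}\frac{n!}{k^n}h^0(X,E^k)\ge\beta^n\ge\mathrm{Vol}(\alpha)-\varepsilon.$$
This proves (d). ∎

**(5.4) Proof of (e).** By Corollary 2.9, the functions $\widehat h^q$ with $q>0$ vanish on the Kähler cone, which is open.

Conversely, suppose that they vanish on an open set $O$. Let $\alpha\in O$ and $x\in X$. By Bertini's theorem we may choose $\Sigma$ to contain $x$. For small $t>0$, all the classes $\alpha-qt\omega$ with $q\le n$ lie in $O$.

Apply Lemma 4.2 with $m=\lceil tk\rceil$. It shows that the sections of $E^k$ vanishing to order at least $m$ at $x$ form a module of dimension
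$$h^0(X,E^k)-\frac{t^nk^n}{n!}+o(k^n).$$
They are exactly the sections of $\pi^*E^k\otimes\mathcal O(-mD)$, where $\pi$ is the blow-up of $x$ and $D=\pi^{-1}(x)$. Applying (d) on $X$ and on the blow-up, we find
$$\mathrm{Vol}(\pi^*\alpha-t\{D\})=\mathrm{Vol}(\alpha)-t^n\qquad\text{for all small }t>0.\tag{5.5}$$
In particular $\mathrm{Vol}(\alpha)>0$, so $\alpha$ contains a positive current $T_{\min}$ with minimal singularities.

Suppose that $T_{\min}$ has Lelong number $\nu>0$ at $x$. For $0<t\le\nu$ and every positive current $T\in\alpha$, the current $\pi^*T-t[D]$ is positive, and it agrees with $T$ off $D$. This gives $\mathrm{Vol}(\pi^*\alpha-t\{D\})\ge\mathrm{Vol}(\alpha)$, contradicting (5.5).

All Lelong numbers of $T_{\min}$ therefore vanish, and $\alpha$ is nef by the regularization theorem of [Dem92]. The open set $O$ is thus contained in the nef cone, hence in its interior, the Kähler cone. ∎
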